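\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Global recovery of nonlinear terms]{Global recovery of general nonlinear terms in semilinear hyperbolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery of $F$ in the equation $\pd_t^2u-\Delta_gu+F(t,x,u)=0$ on $(0,T)\times M$. Here $(M,g)$ is any compact Riemannian manifold with boundary of dimension $n\geq2$, and $F$ is any smooth function vanishing at $u=0$. We prove that the lateral Dirichlet-to-Neumann map, restricted to inputs of arbitrarily small amplitude, determines $F(t,x,u)$ for all $u\in\R$ at every point of the optimal causal domain where $F$ is not linear in $u$. At the other points only a linear potential is left. We recover it when it is independent of time on a long enough final interval, or when the final state is observed. The first result holds with data on any open part of a strictly convex boundary, and we show that it fails for partial data on a planar annulus.
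\end{abstract}

\maketitle

\section{Introduction}
\subsection{Statement of the problem}
Throughout, $(M,g)$ is a compact connected smooth Riemannian manifold of dimension $n\geq2$ with nonempty boundary, $d$ is its distance function, and $T>0$. We write $Q=[0,T]\times M$, $\Sigma=[0,T]\times\pd M$ and $\Box_g=\pd_t^2-\Delta_g$. We ask whether the response of the equation
\begin{equation}\label{wave}
\Box_gu+F(t,x,u)=0,\qquad (t,x)\in Q,
\end{equation}
to boundary excitations determines the function $F$.

\subsection{Motivations}
The function $F$ is the constitutive law of the medium, and there is in general no reason for it to be analytic in $u$. Small solutions of \eqref{wave} only see $F$ near $u=0$, while large solutions may blow up before they can be observed. To recover the whole law one needs solutions that take a prescribed value at a prescribed interior point and still exist up to time $T$. One must then extract information about that single point from the boundary.

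\subsection{Known results}
Linearization was introduced in this subject by Isakov \cite{Is} for parabolic equations; see \cite{IS} for elliptic ones. Kian \cite{Ki} adapted it to \eqref{wave}, for $n=2,3$ and $F$ of polynomial growth. From lateral data on an open set $\gamma\subset\pd M$, he recovers $F(t,x,u)$ for $x\in\gamma$ and $u$ in a bounded interval. On a simple manifold or a Euclidean domain, using also initial and final data, he recovers $F$ on $\Sigma$ and at $t=0$. The values of $F$ for $t>0$ and $x\in\Int M$ are not reached.

Most interior results rely on the interaction of small waves, discovered by Kurylev, Lassas and Uhlmann \cite{KLU}, and give Taylor coefficients of $F$ at $u=0$; see \cite{FeO,HUZ,LLPT,LUW,LLL}. The most complete one that we know is due to Chen, Lu and Zhang \cite{CLZ}. On a Lorentzian manifold of dimension $1+3$ without null cut points, they recover from a local source-to-solution map a term that is analytic in $u$ and nowhere linear.

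The interior results that we know for non-analytic terms are Euclidean and assume some structure. S\'a Barreto and Stefanov \cite{SS} treat terms that are odd in $u$ and compactly supported in $x$, for $n=2,3$. Terms of quintic type in $\R^3$ are recovered from scattering data in \cite{HKV,SUW}.

When $F=V(t,x)u$, the boundary control method \cite{Be,KKL} recovers a time-independent $V$ on any manifold. It rests on unique continuation \cite{Ta}, which can fail for time-dependent coefficients \cite{Al}. Smooth time-dependent potentials have been recovered on simple manifolds \cite{KO}, when the geodesic ray transform is injective \cite{FIKO}, under curvature bounds \cite{AFO}, and in the presence of a smooth foliation by null cones \cite{FiO}.

\subsection{Preliminary results}
Let $\mathcal A$ be the set of real functions $F\in\mathcal C^\infty(Q\times\R)$ with $F(t,x,0)=0$. No growth condition is imposed. For a nonempty open set $\gamma\subset\pd M$, let $\mathcal H_\gamma$ be the set of real functions in $\mathcal C_0^\infty((0,T]\times\gamma)$. For $f\in\mathcal H_{\pd M}$, the problem
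\begin{equation}\label{ibvp}
\Box_gu+F(t,x,u)=0\ \text{ in }Q,\qquad u|_\Sigma=f,\qquad u|_{t=0}=\pd_tu|_{t=0}=0
\end{equation}
has at most one solution $u_{F,f}\in\mathcal C^\infty(Q)$ (see Lemma \ref{forward} in the Appendix). Let $\mathcal K_F$ be the set of $f$ for which this solution exists. On $\mathcal K_F$ we define
$$\mathcal N_{F,\gamma}f=\pd_\nu u_{F,f}|_{(0,T)\times\gamma},\qquad \mathcal B_Ff=(u_{F,f},\pd_tu_{F,f})|_{t=T},$$
where $\nu$ is the outward unit normal. Two terms $F_1,F_2\in\mathcal A$ are compared only on the set
$$\mathcal K_{\gamma,L}=\{f\in\mathcal H_\gamma\cap\mathcal K_{F_1}\cap\mathcal K_{F_2}:\ \norm f_{L^\infty(\Sigma)}<L\},$$
where $L>0$ is arbitrarily small.

By finite speed of propagation, lateral data on $\gamma$ carry no information outside the closure of
$$D_\gamma^{\max}=\{(t,x)\in(0,T)\times\Int M:\ d(x,\gamma)<t<T-d(x,\gamma)\}.$$

\begin{Def}\label{visible}
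The set $D_\gamma$ consists of the points $(t,x)\in(0,T)\times\Int M$ for which there are $y\in\gamma$ with $d(x,y)<t<T-d(x,y)$, and a shortest path from $x$ to $y$ that meets $\pd M$ only at $y$, transversally.
\end{Def}

A shortest path to the boundary is normal to it. Hence $D_\gamma=D_\gamma^{\max}$ on every manifold when $\gamma=\pd M$. The same equality holds for every $\gamma$ when $\pd M$ is strictly convex.

\subsection{Main results}
Our first result uses lateral data only.

\begin{thm}\label{t1}
Let $F_1,F_2\in\mathcal A$ and $L>0$, and assume that
\begin{equation}\label{t1a}
\mathcal N_{F_1,\gamma}f=\mathcal N_{F_2,\gamma}f,\qquad f\in\mathcal K_{\gamma,L}.
\end{equation}
Set $q(t,x)=\pd_uF_1(t,x,0)-\pd_uF_2(t,x,0)$. Then, for all $(t,x)\in D_\gamma$ and all $\lambda\in\R$,
\begin{equation}\label{t1b}
F_1(t,x,\lambda)-F_2(t,x,\lambda)=q(t,x)\lambda,\qquad q(t,x)\,\pd_u^2F_1(t,x,\lambda)=0.
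\end{equation}
In particular, if the points $(t,x)$ at which $F_1(t,x,\cdot)$ is not linear are dense in $D_\gamma$, then $F_1=F_2$ on $D_\gamma\times\R$.
\end{thm}

The next two results recover the linear part where $F$ is linear as well. Put $R=\max_{x\in M}d(x,\pd M)$.

\begin{thm}\label{t2}
Assume \eqref{t1a} with $\gamma=\pd M$. Assume also that, for some $T_0\geq0$ with $T-T_0>2R$, the functions $\pd_uF_j(t,x,0)$, $j=1,2$, are independent of $t\in[T_0,T]$. Then $F_1=F_2$ on $D^{\max}_{\pd M}\times\R$. In particular, if $F_1,F_2$ are independent of $t$ and $T>2R$, then $F_1=F_2$ on $M\times\R$.
\end{thm}

\begin{thm}\label{t3}
Let $F_1,F_2\in\mathcal A$ and $L>0$, and assume that
\begin{equation}\label{t3a}
\mathcal B_{F_1}f=\mathcal B_{F_2}f,\qquad f\in\mathcal K_{\pd M,L}.
\end{equation}
Then $F_1(t,x,\lambda)=F_2(t,x,\lambda)$ whenever $d(x,\pd M)<t\leq T$ and $\lambda\in\R$.
\end{thm}

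Finally, $D_\gamma$ cannot be replaced by $D_\gamma^{\max}$ in Theorem \ref{t1}, even if inputs of every size are allowed.

\begin{thm}\label{t4}
There are an annulus $M\subset\R^2$, an arc $\gamma\subset\pd M$, a time $T$ and $F_1,F_2\in\mathcal A$ with the following properties. For every $f\in\mathcal H_\gamma$, problem \eqref{ibvp} has the same solutions for $F_1$ and for $F_2$. However, $(F_1-F_2)(t,x,\cdot)$ is not linear for $(t,x)$ in a nonempty open subset of $D_\gamma^{\max}$.
\end{thm}

\subsection{Comments about the main results}
Theorems \ref{t1}--\ref{t3} require no analyticity, parity or growth condition on $F$. They hold in every dimension $n\geq2$, and they allow conjugate points and trapped geodesics. To our knowledge they are the first results that recover a general term $F(t,x,u)$ in the interior for all values of $u$, even on a Euclidean domain. Theorem \ref{t2} also appears to be new for linear equations. It shows that a potential compactly supported in time is determined by the Dirichlet-to-Neumann map on every compact manifold.

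The closure of $D_\gamma$ contains $[0,T]\times\gamma$, where $q=0$ by \cite[Theorem 3.1]{Ki}. Thus \eqref{t1a} also gives $F_1=F_2$ on $[0,T]\times\gamma\times\R$, which extends the conclusion of \cite[Theorem 1.1]{Ki} to all amplitudes.

The regions obtained with full data are optimal. Indeed, $u_{F,f}$ vanishes for $t\leq d(x,\pd M)$, so $F$ plays no role there. If $F_1=F_2$ on $D^{\max}_{\pd M}\times\R$, then $u_{F_1,f}-u_{F_2,f}$ solves a linear wave equation whose source vanishes for $t\leq T-d(x,\pd M)$. It therefore vanishes on that set, and \eqref{t1a} holds. So for a term $F_1$ that is nonlinear on a dense set, equality of the full lateral data is \emph{equivalent} to equality on $D^{\max}_{\pd M}\times\R$.

One case is left open. If $F_1$ is linear on an open set and its linear part depends on time up to $t=T$, we do not prove that lateral data force $q=0$ on that set. This case contains the linear problem for time-dependent potentials on a general manifold. Our hypotheses also differ from those of earlier work in two respects. We take $F$ smooth and use the nonlinear map, whereas \cite{Ki} takes $F\in\mathcal C^3$ and uses first derivatives of the map at special inputs. And our metric is independent of time, unlike those of \cite{CLZ,FiO}.

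Several ingredients are borrowed. Linearization at a nonzero solution goes back to \cite{Is}, and it is combined with wave interactions in \cite{SUW}. Solutions concentrated at a point are used in \cite{HKV}. The three-wave configuration of Section \ref{s4} comes from \cite{CLOP}, and the recovery of a potential from the subprincipal amplitudes of Gaussian beams comes from \cite{FeO}. The quadratic case is treated in \cite{CLZ,LLPT}, and our splitting into a cubic and a quadratic case follows \cite{CLZ}. The idea of controlling a potential by the flux through the front of a delayed wave is taken from \cite{KRS,FiO}. The main new steps are Proposition \ref{focus}, which reaches every value of $u$ whatever the growth of $F$, and the localization in Section \ref{s5}, which removes the geometric assumptions.

\subsection{Outline}
Section \ref{s2} linearizes the problem at an arbitrary solution. Section \ref{s3} constructs solutions with a prescribed interior value. Sections \ref{s4} and \ref{s5} recover the linearized potential, from lateral data and from the final state respectively. Theorems \ref{t1}--\ref{t3} are proved in Section \ref{s6}, and Theorem \ref{t4} in Section \ref{s7}. The Appendix contains the facts about the forward problem that we use. The symbols $O(\eps^\infty)$ and $O(\rho^{-\infty})$ always refer to every $\mathcal C^m$ norm.

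\section{Linearization of the inverse problem}\label{s2}
Given real functions $V,B,E\in\mathcal C^\infty(Q)$, consider the linear problem
\begin{equation}\label{lin}
(\Box_g+V)v=H\ \text{ in }Q,\qquad v|_\Sigma=h,\qquad v|_{t=0}=\pd_tv|_{t=0}=0.
\end{equation}
Let $h_0,\dots,h_3\in\mathcal C_0^\infty((0,T)\times\gamma)$ be complex valued. For $k,l\in\{1,2,3\}$, let $v_k$ solve \eqref{lin} with $(H,h)=(0,h_k)$, and let $v_{kl}$ solve it with $(H,h)=(-Bv_kv_l,0)$. Let $v_0$ solve $(\Box_g+V)v_0=0$ with Dirichlet data $h_0$ and zero Cauchy data at $t=T$. We define
\begin{equation}\label{I}
I=\int_Q\big(Ev_1v_2v_3+B(v_1v_{23}+v_2v_{13}+v_3v_{12})\big)v_0\,dV_g\,dt .
\end{equation}
For $f\in\mathcal K_{\gamma,L}$ and $j=1,2$, we put
\begin{equation}\label{coef}
V_j=\pd_uF_j(\cdot,u_{F_j,f}),\qquad B_j=\pd_u^2F_j(\cdot,u_{F_j,f}),\qquad E_j=\pd_u^3F_j(\cdot,u_{F_j,f}),
\end{equation}
and we denote by $I_j$ the corresponding integral \eqref{I}.

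\begin{prop}\label{linear}
Let $f\in\mathcal K_{\gamma,L}$. For $h\in\mathcal H_\gamma$, let $v^{(j)}$ solve \eqref{lin} with $V=V_j$ and $H=0$.
\begin{itemize}
\item[(a)] If \eqref{t1a} holds, then $\pd_\nu v^{(1)}=\pd_\nu v^{(2)}$ on $(0,T)\times\gamma$, and $I_1=I_2$ for all $h_0,\dots,h_3$.
\item[(b)] If $\gamma=\pd M$ and \eqref{t3a} holds, then $v^{(1)}$ and $v^{(2)}$ have the same Cauchy data at $t=T$.
\end{itemize}
\end{prop}

\begin{proof}
By multilinearity we may take the $h_k$ real. By Lemma \ref{forward}, the input $f+\sum_{k=1}^3s_kh_k$ belongs to $\mathcal K_{\gamma,L}$ for small $s$, and the solutions depend smoothly on $s$. Their first and second derivatives at $s=0$ are $v_k$ and $v_{kl}$. The same argument applies to $f+sh$, which proves the claims about $v^{(j)}$.

The derivative $v_{123}=\pd_{s_1}\pd_{s_2}\pd_{s_3}u|_{s=0}$ solves \eqref{lin} with $h=0$ and with $-H$ equal to the factor of $v_0$ in \eqref{I}. Green's formula gives $I_j=\int_\Sigma h_0\,\pd_\nu v_{123}$, which is independent of $j$ by \eqref{t1a}.
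\end{proof}

\section{Solutions with a prescribed interior value}\label{s3}
We embed $(M,g)$ in a closed manifold $(\tilde M,g)$ of the same dimension. For a unit vector $\theta$ at $x$, we denote by $\sigma_\theta$ the geodesic of $\tilde M$ with $\sigma_\theta(0)=x$ and $\dot\sigma_\theta(0)=\theta$. Vectors and covectors are identified by means of $g$.

\subsection{Admissible directions}
We call a unit vector $\theta$ at $x\in\Int M$ \emph{admissible}, with exit time $\ell>0$, if for some $\delta>0$ the following hold:
\begin{itemize}
\item[(i)] $\sigma_\theta([-\delta,\ell))\subset\Int M$, and $\sigma_\theta$ meets $\pd M$ transversally at $\sigma_\theta(\ell)\in\gamma$;
\item[(ii)] $x$ has no conjugate point along $\sigma_\theta|_{[-\delta,\ell]}$;
\item[(iii)] $d(\sigma_\theta(-\delta),\sigma_\theta(\ell))>\ell-\delta$.
\end{itemize}
These conditions are open in $(x,\theta)$, and $\ell$ depends continuously on $(x,\theta)$.

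Let $\ell'>\ell$ be close to $\ell$, and let $\Theta$ be a small enough neighborhood of $\theta$ in $S_xM$. For $\theta'\in\Theta$, the segment $\sigma_{\theta'}|_{[-\delta,\ell']}$ crosses $\pd M$ exactly once, transversally and in $\gamma$, and it ends outside $M$. Moreover,
\begin{equation}\label{inj}
\Theta\ni\theta'\mapsto\sigma_{\theta'}(s)\ \text{ is injective for every }s\in[-\delta,\ell']\setminus\{0\}.
\end{equation}
Otherwise, by compactness, $\exp_x$ would fail to be injective near some point $s\theta$, contrary to (ii).

Let $\mathcal O$ be the open set of points $(t,x)$ such that some admissible direction at $x$ satisfies $\ell<t<T-\ell$.

\begin{lem}\label{dense}
Let $\sigma:[0,\ell]\to M$ be a unit speed shortest path as in Definition \ref{visible}. For all small $s>0$, the vector $\dot\sigma(s)$ is admissible with exit time $\ell-s$. In particular $D_\gamma\subset\overline{\mathcal O}$.
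\end{lem}

\begin{proof}
Take $\delta=s/2$. Condition (i) is clear, and (iii) holds because $d(\sigma(s/2),\sigma(\ell))=\ell-s/2$. No two points of $\sigma((0,\ell))$ are conjugate, since $\sigma$ is minimizing. The points conjugate to $\sigma(\ell)$ are isolated. Hence (ii) holds for small $s>0$.
\end{proof}

\subsection{Focusing solutions}
\begin{prop}\label{focus}
Let $\theta$ be an admissible direction at $x_0$ with exit time $\ell$. Let $\ell<t_0<T$ and $\lambda\in\R$. There are inputs $f_\eps\in\mathcal H_\gamma$, $0<\eps<1$, with $\norm{f_\eps}_{L^\infty}\to0$ as $\eps\to0$, and with the following property. For every $F\in\mathcal A$, we have $f_\eps\in\mathcal K_F$ for small $\eps$, and
$$\lim_{\eps\to0}u_{F,f_\eps}(t_0,x_0)=\lambda.$$
\end{prop}

\begin{proof}
\emph{Step 1: a free wave.} Choose $\ell'<t_0$ and $\Theta$ as above. We use normal coordinates centered at $x_0$, and a cutoff $\chi$ supported in the chart and equal to $1$ near $x_0$. Let $w$ be a Schwartz function on $\R^n$ such that $\hat w$ is compactly supported in the open cone over $\Theta$. On $\R\times\tilde M$ we put
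$$U_\eps[w](t,\cdot)=e^{i(t-t_0)\sqrt{-\Delta_g}}\big(\chi\,w(\cdot/\eps)\big).$$
For integers $k\geq0$ and $m\geq-k$, the spectral theorem and scaling give
\begin{equation}\label{Uest}
\norm{\pd_t^kU_\eps[w](t,\cdot)}_{H^m(\tilde M)}\leq C\eps^{\frac n2-k-m}\norm w_{H^{k+m}(\R^n)}.
\end{equation}
In dimension $n$ we have the interpolation inequality
\begin{equation}\label{GN}
\norm v_{L^\infty}\leq C\norm v_{L^2}^{1/2}\norm v_{H^n}^{1/2}.
\end{equation}
Therefore $\norm{U_\eps[w]}_{L^\infty}\leq C\norm w_{H^n}$, with $C$ independent of $\eps$ and $w$.

The semiclassical wave front set of $\chi\,w(\cdot/\eps)$ lies in $\{x_0\}\times\supp\hat w$, away from the zero section. By Egorov's theorem \cite[Chapters 11 and 15]{Zw}, it is transported by the geodesic flow. Thus $U_\eps[w]=O(\eps^\infty)$ on compact sets disjoint from
$$Z[w]=\{(t,\sigma_{\xi/|\xi|}(t_0-t)):\ t\in\R,\ \xi\in\supp\hat w\}.$$

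Fix such a $w$ with $w(0)=\lambda$, and set $t_1=t_0-\ell'>0$. For $t_2>t_1$ close to $t_1$, the set $Z[w]$ does not meet $[t_1,t_2]\times M$. The set $Z[w]\cap([t_1,t_0]\times\pd M)$ is a compact subset of $(t_2,t_0)\times\gamma$. Choose a real $\beta\in\mathcal C_0^\infty((t_2,t_0)\times\gamma)$ equal to $1$ near this set, and define
$$f_\eps=\beta\operatorname{Re}U_\eps[w]\big|_\Sigma .$$
Let $v_\eps$ solve \eqref{lin} with $V=H=0$ and $h=f_\eps$. Let $\eta(t)$ be smooth, equal to $0$ for $t\leq t_1$ and to $1$ for $t\geq t_2$. On $[0,t_0]\times M$, the function $v_\eps-\eta\operatorname{Re}U_\eps[w]$ has source and boundary values $O(\eps^\infty)$. By \eqref{energy} it is $O(\eps^\infty)$. Hence, for $t\leq t_0$, $k\geq0$ and $m\geq\max(-k,-1)$,
\begin{equation}\label{vk}
\norm{\pd_t^kv_\eps(t,\cdot)}_{H^m(M)}\leq C\eps^{\frac n2-k-m}.
\end{equation}

Near $t=t_0$ and at later times, $v_\eps$ vanishes on the boundary. With $A$ the square root of the positive Dirichlet Laplacian, we get for $t\geq t_0$
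$$v_\eps(t)=\cos((t-t_0)A)v_\eps(t_0)+A^{-1}\sin((t-t_0)A)\pd_tv_\eps(t_0).$$
Both Cauchy data lie in the domain of every power of $A$. On such functions $\norm{A^m\cdot}_{L^2}$ is equivalent to the $H^m(M)$ norm for $m\geq-1$. So \eqref{vk} holds on all of $[0,T]$, whatever the reflections and caustics. Using \eqref{GN} we conclude that
\begin{equation}\label{vest}
\norm{v_\eps}_{H^m(Q)}\leq C_m\eps^{\frac n2-m}\ \ (m\geq0),\qquad\norm{v_\eps}_{L^\infty(Q)}\leq C,\qquad v_\eps(t_0,x_0)\to\lambda .
\end{equation}

\emph{Step 2: the inputs are small.} Let $(t,x)\in\supp\beta$ and $r>0$. By \eqref{inj}, at most one $\theta'\in\Theta$ satisfies $\sigma_{\theta'}(t_0-t)=x$. Cutting $\hat w$ off to a thin cone about this direction, we write $w=w'+w''$ with $\norm{w'}_{H^n}\leq r$ and $(t,x)\notin Z[w'']$. This is possible because $n\geq2$. Then $|U_\eps[w]|\leq Cr+O(\eps^\infty)$ in a neighborhood of $(t,x)$. By compactness, $\limsup\norm{f_\eps}_{L^\infty}\leq Cr$, and $r$ is arbitrary.

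\emph{Step 3: the nonlinear problem.} Let $\mathcal S$ be the set of $s\in[0,1]$ such that $sf_\eps\in\mathcal K_F$ and $z_s=u_{F,sf_\eps}-sv_\eps$ satisfies $\norm{z_s}_{L^\infty}\leq1$. Then $0\in\mathcal S$. For $s\in\mathcal S$, the solution $u_{F,sf_\eps}$ is bounded independently of $s$ and $\eps$. The function $z_s$ has zero initial and boundary data, and
$$\Box_gz_s=-F(\cdot,sv_\eps+z_s),\qquad|F(\cdot,sv_\eps+z_s)|\leq C(|v_\eps|+|z_s|).$$
The energy estimate and Gronwall's lemma give $\norm{z_s}_{H^1(Q)}\leq C\eps^{n/2}$. By \eqref{energy} and \eqref{moser},
$$\norm{z_s}_{H^{m+1}(Q)}\leq C_m\big(\norm{v_\eps}_{H^m(Q)}+\norm{z_s}_{H^m(Q)}\big).$$
By induction,
\begin{equation}\label{zest}
\norm{z_s}_{H^{m+1}(Q)}\leq C_m\eps^{\frac n2-m},\qquad m\geq0.
\end{equation}
We now interpolate in dimension $n+1$, with $\alpha=\frac{n+1}{2n}<1$:
$$\norm{z_s}_{L^\infty(Q)}\leq C\norm{z_s}_{L^2(Q)}^{1-\alpha}\norm{z_s}_{H^n(Q)}^{\alpha}\leq C\eps^{\frac n2-(n-1)\alpha}=C\eps^{\frac1{2n}} .$$
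Fix $\eps$ so small that the right side is less than $1$. Then $\mathcal S$ is open by Lemma \ref{forward}. It is closed by \eqref{zest} and the Arzel\`a--Ascoli theorem. Hence $1\in\mathcal S$, and the last estimate together with \eqref{vest} completes the proof.
\end{proof}

\section{Recovery of a time-dependent coefficient from nonlinear interactions}\label{s4}
\begin{thm}\label{inter}
Let $V_j,B_j,E_j\in\mathcal C^\infty(Q)$, $j=1,2$, be real, and assume that $I_1=I_2$ for all $h_0,\dots,h_3$. Then $(V_1-V_2)B_j=0$ on $\mathcal O$ for $j=1,2$.
\end{thm}

We extend $V_1,V_2$ smoothly to $\R\times\tilde M$ and put $W=V_1-V_2$.

\subsection{Gaussian beam solutions}
Let $\langle\cdot,\cdot\rangle$ be the complex bilinear form on covectors with $\langle(\tau,\xi),(\tau,\xi)\rangle=\tau^2-|\xi|_g^2$. Put $\mathcal T_\varphi a=2\langle d\varphi,da\rangle+(\Box_g\varphi)a$. Then
\begin{equation}\label{conj}
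(\Box_g+V)(e^{i\rho\varphi}a)=e^{i\rho\varphi}\big(-\rho^2\langle d\varphi,d\varphi\rangle a+i\rho\,\mathcal T_\varphi a+(\Box_g+V)a\big).
\end{equation}

\begin{lem}\label{beam}
Let $J$ be a compact interval and $c:J\to\tilde M$ a unit speed geodesic. Assume that $c$ meets $\pd M$ exactly once, transversally, at a time $t_*\in\Int J$. Let $\mu(t)=(t,c(t))$ and $\kappa\in\R\setminus\{0\}$. There are a phase $\varphi$ and amplitudes $a^{(j)}\sim\sum_{m\geq0}\rho^{-m}a_m^{(j)}$, $j=1,2$, supported in an arbitrarily thin tube about $\mu$, with these properties:
\begin{itemize}
\item[(a)] $\varphi=0$ and $d\varphi=\kappa(dt-\dot c)$ on $\mu$, and $\operatorname{Im}\varphi\geq C^{-1}\operatorname{dist}(\cdot,\mu)^2$;
\item[(b)] $\varphi$ and $a_0=a_0^{(j)}$ are independent of $j$, and $a_0$ does not vanish on $\mu$;
\item[(c)] $(\Box_g+V_j)(e^{i\rho\varphi}a^{(j)})=O(\rho^{-\infty})$ on $J\times\tilde M$, and $e^{i\rho\varphi}(a^{(j)}-a_0)=O(\rho^{-\infty})$ on $J\times\pd M$;
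\item[(d)] $\displaystyle\frac{a_1^{(1)}-a_1^{(2)}}{a_0}(\mu(t))=\frac i{2\kappa}\int_{t_*}^tW(\mu(s))\,ds$.
\end{itemize}
\end{lem}

\begin{proof}
The classical construction of Gaussian beams \cite{Ra}, \cite[Section 2.4]{KKL} gives a phase satisfying (a) such that $\langle d\varphi,d\varphi\rangle$ vanishes to infinite order on $\mu$. It remains to solve, to infinite order on $\mu$,
$$\mathcal T_\varphi a_0=0,\qquad\mathcal T_\varphi a_m^{(j)}=i(\Box_g+V_j)a_{m-1}^{(j)}.$$
Take coordinates $(s,z)$ in which $\mu=\{z=0\}$ and $\R\times\pd M=\{s=0\}$. Along $\mu$, the first order part of $\mathcal T_\varphi$ is $2\kappa\,d/dt$. So the Taylor coefficients in $z$ of the amplitudes satisfy a triangular system of linear differential equations in $s$, with arbitrary values at $s=0$. We prescribe there the Taylor series $1$ for $a_0$, and $0$ for $a_m^{(j)}$ with $m\geq1$. Borel summation and a cutoff give (b) and (c). Finally $\mathcal T_\varphi(a_1^{(1)}-a_1^{(2)})=iWa_0$ and $\mathcal T_\varphi a_0=0$ on $\mu$, which gives (d).
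\end{proof}

\subsection{Proof of Theorem \ref{inter}}
Let $p=(t_0,x_0)\in\mathcal O$, and let $\theta$ be an admissible direction at $x_0$ with $\ell<t_0<T-\ell$. Choose $\ell'>\ell$ satisfying the same inequalities. We omit the index $j$ when it plays no role.

\emph{Step 1: four rays.} Let $\omega\perp\theta$ be a unit vector and $r>0$ small. Set
$$\theta_1=\theta,\quad\theta_{2,3}=\cos r\,\theta\pm\sin r\,\omega,\qquad\kappa_0=\cos r-1,\quad\kappa_1=-1-\cos r,\quad\kappa_2=\kappa_3=1,$$
and consider the rays
\begin{align*}
\mu_0(t)&=(t,\sigma_\theta(t-t_0)),&&t\in[t_0-\delta,t_0+\ell'],\\
\mu_k(t)&=(t,\sigma_{\theta_k}(t_0-t)),&&t\in[t_0-\ell',t_0+\delta],\quad k=1,2,3.
\end{align*}
Apply Lemma \ref{beam} to $(\mu_k,\kappa_k)$. Denote the crossing time by $t_k$, the phase by $\varphi_k$, and the amplitude by $a^k\sim\sum_m\rho^{-m}a^k_m$. At $p$ we have $d\varphi_0=\kappa_0(dt-\theta)$ and $d\varphi_k=\kappa_k(dt+\theta_k)$ for $k\geq1$. These four covectors sum to zero.

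For $1\leq k<l\leq3$, let $Q_{kl}=\langle d(\varphi_k+\varphi_l),d(\varphi_k+\varphi_l)\rangle$. At $p$, the number $Q_{kl}=2\kappa_k\kappa_l(1-g(\theta_k,\theta_l))$ is real and nonzero, and $\sum Q_{kl}=\langle d\varphi_0,d\varphi_0\rangle=0$. It follows that $S=\sum Q_{kl}^{-1}$ satisfies
\begin{equation}\label{S}
S(p)=-\frac{Q_{12}^2+Q_{13}^2+Q_{23}^2}{2Q_{12}Q_{13}Q_{23}}(p)\neq0.
\end{equation}

\emph{Step 2: the linear waves.} Put $y=\sigma_\theta(\ell)$ and
$$\mathcal P=\{(t,x):\ t+d(x,y)\leq t_0+\ell+\eta\},\qquad\eta>0.$$
The points $p$ and $\mu_0(t_0+\ell)$ are interior to $\mathcal P$. By (iii), for small $\eta$ and $r$ the endpoints $\mu_k(t_0+\delta)$, $k\geq1$, lie outside $\mathcal P$. The other endpoints of these three rays lie outside $\R\times M$.

Take thin tubes, and let $h_k=e^{i\rho\varphi_k}a_0^k|_\Sigma$. These inputs are independent of $j$ and supported in $(0,T)\times\gamma$, and $\supp h_0$ lies in the interior of $\mathcal P$. Let $G_k$ be the beam $e^{i\rho\varphi_k}a^k$, cut off in time very near the two ends of $\mu_k$. For $k\geq1$, the error due to this cutoff vanishes on $\mathcal P$. By \eqref{energy} and finite speed of propagation,
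$$v_k=G_k+O(\rho^{-\infty})\ \text{ on }\mathcal P\cap Q,\qquad k=1,2,3,$$
where the remainder is the restriction of a function that is $O(\rho^{-\infty})$ on $Q$. In the same way, $v_0$ is supported in $\mathcal P$, it is bounded by a power of $\rho$, and $v_0=G_0+O(\rho^{-\infty})$ for $t\geq t_0-\delta/2$.

\emph{Step 3: the quadratic waves.} By \eqref{inj}, the rays $\mu_1,\mu_2,\mu_3$ meet pairwise only at $p$. So for $1\leq k<l\leq3$, the product $G_kG_l$ is $O(\rho^{-\infty})$ outside any neighborhood of $p$. Near $p$ we have $Q_{kl}\neq0$. By \eqref{conj} we can solve
$$(\Box_g+V)\big(e^{i\rho(\varphi_k+\varphi_l)}b^{kl}\big)=-BG_kG_l+O(\rho^{-\infty}),\qquad b^{kl}\sim\rho^{-2}\sum_{m\geq0}\rho^{-m}b_m^{kl},$$
by successive divisions by $Q_{kl}$. The first two terms are given by
\begin{equation}\label{b}
Q_{kl}b_0^{kl}=Ba_0^ka_0^l,\qquad Q_{kl}b_1^{kl}=B(a_1^ka_0^l+a_0^ka_1^l)+i\mathcal T_{\varphi_k+\varphi_l}b_0^{kl}.
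\end{equation}
We cut $b^{kl}$ off to a small neighborhood of $p$, which only creates errors $O(\rho^{-\infty})$. As in Step 2, we obtain $v_{kl}=e^{i\rho(\varphi_k+\varphi_l)}b^{kl}+O(\rho^{-\infty})$ on $\mathcal P\cap Q$.

\emph{Step 4: the integral.} Since $v_0$ is supported in $\mathcal P$, Steps 2 and 3 give
$$I_j=\int e^{i\rho\Phi}A^{(j)}\,dV_g\,dt+O(\rho^{-\infty}),\qquad\Phi=\sum_{k=0}^3\varphi_k,\qquad A^{(j)}\sim\sum_{m\geq0}\rho^{-m}A_m^{(j)},$$
with amplitudes supported near $p$. We have $\Phi(p)=0$, $d\Phi(p)=0$ and $\operatorname{Im}\Phi\geq C^{-1}\operatorname{dist}(\cdot,p)^2$. By rescaling and dominated convergence, $\rho^{(n+1)/2}\int e^{i\rho\Phi}a\to c_0\,a(p)$ for smooth $a$ supported near $p$, with $c_0\neq0$. Hence $I_1=I_2$ implies:
\begin{equation}\label{laplace}
\text{if }A_m^{(1)}=A_m^{(2)}\text{ near $p$ for all }m<m_0,\text{ then }A^{(1)}_{m_0}(p)=A^{(2)}_{m_0}(p).
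\end{equation}

Put $\Pi=\prod_{k=0}^3a_0^k$, which is independent of $j$ and nonzero at $p$. Put $\Xi_j=\sum_{k=0}^3a_1^k/a_0^k$, computed with the potential $V_j$. Near $p$,
\begin{equation}\label{A01}
A_0^{(j)}=E_j\Pi,\qquad A_1^{(j)}=E_j\Pi\,\Xi_j.
\end{equation}
If $E_j$ vanishes near $p$, then \eqref{b} also gives
\begin{equation}\label{A23}
A_2^{(j)}=B_j^2S\,\Pi,\qquad A_3^{(j)}=B_j^2S\,\Pi\,\Xi_j+B_j\mathcal LB_j,
\end{equation}
where $\mathcal L$ is a linear first order differential operator independent of $j$.

Since $p\in\mathcal O$ is arbitrary, \eqref{laplace} and \eqref{A01} show that $E_1=E_2$ on $\mathcal O$. Let $\mathcal O_1=\mathcal O\cap\{E_1\neq0\}$, and let $\mathcal O_2$ be the interior of $\mathcal O\cap\{E_1=0\}$. By \eqref{S}, \eqref{laplace} and \eqref{A23}, we have $B_1^2=B_2^2$ on $\mathcal O_2$. Let $\mathcal O_3=\mathcal O_2\cap\{B_1\neq0\}$. Near each point of $\mathcal O_3$ we have $B_2=B_1$ or $B_2=-B_1$, so $B_1\mathcal LB_1=B_2\mathcal LB_2$ there. We apply \eqref{laplace} once more, with $m_0=1$ on $\mathcal O_1$ and with $m_0=3$ on $\mathcal O_3$. This gives $\Xi_1(p)=\Xi_2(p)$ for all $p\in\mathcal O_1\cup\mathcal O_3$.

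\emph{Step 5: conclusion.} Let $p\in\mathcal O_1\cup\mathcal O_3$. By Lemma \ref{beam}(d), where we write $t_k'$ for the time at which $\mu_k$ crosses the boundary,
$$\sum_{k=0}^3\frac1{\kappa_k}\int_{t_k'}^{t_0}W(\mu_k(s))\,ds=0.$$
Multiply by $\kappa_0$ and let $r\to0$. The integrals stay bounded and $\kappa_0/\kappa_k\to0$ for $k\geq1$. Hence
$$\int_0^\ell W(t_0+s,\sigma_\theta(s))\,ds=0.$$
For small $s'>0$, the same argument applies at the point $(t_0+s',\sigma_\theta(s'))$ with the direction $\dot\sigma_\theta(s')$. So the integral over $[s',\ell]$ vanishes as well, and differentiation in $s'$ gives $W(p)=0$.

Thus $W=0$ on $\mathcal O_1\cup\mathcal O_3$, while $B_1=B_2=0$ on $\mathcal O_2\setminus\mathcal O_3$. Therefore $WB_j=0$ on $\mathcal O_1\cup\mathcal O_2$, which is dense in $\mathcal O$. \qed

\section{Recovery of a time-dependent coefficient from the final state}\label{s5}
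\begin{thm}\label{final}
Let $V_1,V_2\in\mathcal C^\infty(Q)$ be real. Assume that, for every $h\in\mathcal H_{\pd M}$, the solutions $v^{(j)}$ of \eqref{lin} with $V=V_j$ and $H=0$ have the same Cauchy data at $t=T$. Then $V_1=V_2$ on $\{(t,x)\in Q:\ t>d(x,\pd M)\}$.
\end{thm}

\begin{proof}
Suppose that the support of $W=V_1-V_2$ contains a point $p_*=(t_*,x_*)$ with $t_*>d(x_*,\pd M)$.

\emph{Step 1: a last point of the support.} Write $J^+(t',x')=\{(t,x)\in Q:\ t\geq t'+d(x,x')\}$. Let $p=(t_0,x_0)$ maximize $t$ on the compact set $J^+(p_*)\cap\supp W$. Then
\begin{equation}\label{top}
J^+(p)\cap\supp W=\{p\},\qquad t_0>\ell:=d(x_0,\pd M).
\end{equation}
The cases $\ell=0$ and $t_0=T$ are allowed.

\emph{Step 2: a phase that is smooth near $p$.} Let $y$ be a boundary point nearest to $x_0$. Let $\sigma$ be the inward normal geodesic with $\sigma(0)=y$, so that $\sigma(\ell)=x_0$. For small $\delta>0$ and $0<s\leq2\delta$, the point $\sigma(-s)$ is at distance $s$ from $M$ in $\tilde M$. Every path from $\sigma(-2\delta)$ to $x_0$ meets $\pd M$, so it has length at least $2\delta+\ell$. Thus $\sigma|_{[-2\delta,\ell]}$ is minimizing in $\tilde M$. Consequently $x_0$ is not a cut point of $y'=\sigma(-\delta)$.

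Let $\phi$ be the distance to $y'$ in $\tilde M$. On $M$ it is $1$-Lipschitz and at least $\delta$, and $\phi(x_0)=\ell+\delta$. Choose a small $\delta'\in(0,t_0-\ell)$ and a small neighborhood $\Omega$ of $\dot\sigma(-\delta)$ in $S_{y'}\tilde M$. Then $(\phi,\omega)$ are smooth polar coordinates on the tube
$$\{0<\phi<\phi(x_0)+3\delta',\ \omega\in\Omega\}.$$
Each radial geodesic of this tube enters $M$ transversally and then stays in $\Int M$.

\emph{Step 3: progressing waves.} In the tube put $X=\pd_t+\nabla_g\phi$ and $\mathcal T=2X+\Delta_g\phi$. Extend $V_j$ smoothly in time. Let $a_0$ be a real time-independent solution of $\mathcal Ta_0=0$, compactly supported in $\omega\in\Omega$, with $a_0(x_0)\neq0$. Set $a_{j,0}=a_0$. For $1\leq m\leq N$, with $N=n+4$, solve
$$\mathcal Ta_{j,m}=-(\Box_g+V_j)a_{j,m-1},\qquad a_{j,m}|_{\R\times\pd M}=0.$$
The difference $b=a_{1,1}-a_{2,1}$ satisfies $\mathcal Tb=-Wa_0$.

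Let $\tau_0=t_0-\phi(x_0)$, $|\tau-\tau_0|\leq\delta'/2$ and $0<\eps<\delta'/2$. Take $\psi_0\in\mathcal C_0^\infty(\tau-\eps,\tau)$, nonnegative and of integral $1$, and put $\psi_m(s)=\int_{-\infty}^s\psi_{m-1}$. On $Q'=Q\cap\{t\leq t_0+\delta'\}$, the supports of the functions $\psi_m(t-\phi)$ lie in
$$\{\phi\leq\phi(x_0)+2\delta',\ t\geq t_0-\ell-\delta'\}.$$
So the products $a_{j,m}\psi_m(t-\phi)$ extend by zero to smooth functions on $Q'$ that vanish near $t=0$. We use the input $h=a_0\psi_0(t-\phi)|_\Sigma$, which belongs to $\mathcal H_{\pd M}$. On $Q'$,
$$v^{(j)}=\sum_{m=0}^Na_{j,m}\psi_m(t-\phi)+R_j,\qquad(\Box_g+V_j)R_j=-\psi_N(t-\phi)(\Box_g+V_j)a_{j,N},$$
and $R_j$ has zero initial and boundary data. The source is bounded in $\mathcal C^{N-1}$ uniformly in $\tau$ and $\eps$. By \eqref{energy}, $R_j$ is uniformly bounded in $\mathcal C^2(Q')$. It vanishes for $t-\phi\leq\tau-\eps$. Hence $R_j$ and $dR_j$ are $O(\eps)$ on the front $\{t-\phi=\tau\}$.

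Fix a neighborhood $\mathcal U$ of $p$ in $Q$ whose closure lies over the tube and in $Q'$, and on whose closure $a_0\neq0$ and $|t-\phi-\tau_0|<\delta'/2$. Put $w=v^{(1)}-v^{(2)}$. On the front we have $\psi_0=0$, $\psi_1=1$ and $\psi_m=O(\eps)$ for $m\geq2$. Since $X(t-\phi)=0$, we get $w=b+O(\eps)$ and $Xw=Xb+O(\eps)$ there. Therefore, with $C$ independent of $\tau$ and $\eps$,
\begin{equation}\label{front}
\begin{aligned}
|W|&\leq C(|Xw|+|w|+\eps)&&\text{on }\mathcal U\cap\{t-\phi=\tau\},\\
|v^{(2)}|&\leq C&&\text{on }\mathcal U\cap\{t-\phi\geq\tau\}.
\end{aligned}
\end{equation}

\emph{Step 4: the flux through the front.} Let $\chi(t,x)=\max(t-t_0+\eta-d(x,x_0),0)$. By \eqref{top} and compactness, we can fix $\eta>0$ so small that $\supp(\chi W)\subset\mathcal U$.

The function $w$ solves $(\Box_g+V_1)w=-Wv^{(2)}$ on $Q$. It vanishes on $\Sigma$ and has zero Cauchy data at $t=0$ and at $t=T$. Let $e=w_t^2+|\nabla_gw|^2+w^2$ and $K=2+\norm{V_1}_{L^\infty}$. We multiply the identity
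$$\pd_te-2\operatorname{div}_g(w_t\nabla_gw)=2w_t(\Box_gw+w)$$
by a Lipschitz weight $\zeta\geq0$ and integrate over $Q$. All boundary terms vanish, so
$$\int_Q\big(\zeta_te-2w_t\,g(\nabla_g\zeta,\nabla_gw)\big)\leq\int_Q\zeta\big(Ke+|Wv^{(2)}|^2\big).$$

Take $\zeta=\exp(Kt)\,\chi\,\vartheta(t-\phi)$, with $\vartheta$ smooth, nondecreasing, and zero on $(-\infty,\tau]$. The derivative of $\exp(Kt)$ cancels the term $K\zeta e$. The derivatives of $\chi$ give a nonnegative contribution, because $\chi_t\geq|\nabla_g\chi|$ almost everywhere. The derivatives of $\vartheta$ produce the factor $e+2w_t\,g(\nabla_g\phi,\nabla_gw)$. This factor is nonnegative almost everywhere, and it is at least $|Xw|^2+w^2$ on $\mathcal U$. We obtain
$$\int_{\mathcal U}\chi\,\vartheta'(t-\phi)\,(|Xw|^2+w^2)\leq C\int_Q\chi\,\vartheta(t-\phi)\,|Wv^{(2)}|^2 .$$

Let $\vartheta$ tend to the indicator function of $(\tau,\infty)$, and define
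$$\mathcal E(\tau)=\int_{\{x\in M:\ 0<\tau+\phi(x)<T\}}(\chi W^2)(\tau+\phi(x),x)\,dV_g(x).$$
Fatou's lemma and \eqref{front} give $\mathcal E(\tau)\leq C\int_\tau^\infty\mathcal E(s)\,ds+C\eps^2$. The function $\mathcal E$ does not depend on $\eps$, so we may drop the last term. Also $\mathcal E$ is bounded and vanishes for $|\tau-\tau_0|\geq\delta'/2$. Gronwall's lemma gives $\mathcal E=0$, that is, $\chi W=0$. Since $\chi(p)>0$, this contradicts $p\in\supp W$.
\end{proof}

\section{Recovery of the nonlinear terms}\label{s6}
\textbf{Proof of Theorem \ref{t1}.}
Let $p\in\mathcal O$ and $\lambda\in\R$, and take $f_\eps$ from Proposition \ref{focus}. For small $\eps$ we have $f_\eps\in\mathcal K_{\gamma,L}$. By Proposition \ref{linear} and Theorem \ref{inter}, the coefficients \eqref{coef} associated with $f_\eps$ satisfy $(V_1-V_2)B_j=0$ at $p$. Both $u_{F_1,f_\eps}(p)$ and $u_{F_2,f_\eps}(p)$ tend to $\lambda$. Hence
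\begin{equation}\label{key}
\big(\pd_uF_1(p,\lambda)-\pd_uF_2(p,\lambda)\big)\,\pd_u^2F_j(p,\lambda)=0,\qquad j=1,2.
\end{equation}
By Lemma \ref{dense} and continuity, \eqref{key} holds on $D_\gamma\times\R$.

Subtracting the two identities shows that $(\pd_uF_1-\pd_uF_2)^2(p,\cdot)$ has zero derivative. So the continuous function $(\pd_uF_1-\pd_uF_2)(p,\cdot)$ is constant, and it equals $q(p)$. Since $F_j(p,0)=0$, this gives the first identity in \eqref{t1b}. The second is \eqref{key}. \qed

\medskip
\textbf{Proof of Theorem \ref{t2}.}
We use two published results for real potentials $V\in\mathcal C^\infty(M)$.
\begin{itemize}
\item The Dirichlet-to-Neumann map of $\Box_g+V$ on a time interval of length greater than $2R$ determines $V$ (see \cite{Be}, \cite[Section 4.2]{KKL} and \cite{KOP}).
\item A smooth solution of $(\Box_g+V)w=0$ on $(-S,S)\times M$ with zero lateral Cauchy data vanishes wherever $|t|+d(x,\pd M)<S$ (see \cite{Ta} and \cite[Theorem 3.16]{KKL}).
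\end{itemize}
Apply Proposition \ref{linear} with $f=0$, so that $V_j=\pd_uF_j(\cdot,0)$. Using inputs supported in $t>T_0$, the first result gives $V_1=V_2$ for $t\geq T_0$.

Now let $h\in\mathcal H_{\pd M}$ be arbitrary. On $(T_0,T)\times M$, the function $w=v^{(1)}-v^{(2)}$ solves $(\Box_g+V_1)w=0$ and has zero lateral Cauchy data. By the second result it vanishes near $\{(T_0+T)/2\}\times M$, and hence at all later times. Theorem \ref{final} gives $q=0$ for $t>d(x,\pd M)$, and Theorem \ref{t1} completes the proof. The last assertion follows by taking $T_0=0$ and $t=T/2$. \qed

\medskip
\textbf{Proof of Theorem \ref{t3}.}
By Proposition \ref{linear} and Theorem \ref{final}, for every $f\in\mathcal K_{\pd M,L}$ we have
$$\pd_uF_1(\cdot,u_{F_1,f})=\pd_uF_2(\cdot,u_{F_2,f})\quad\text{on }\{t>d(x,\pd M)\}.$$
By Lemma \ref{dense}, Proposition \ref{focus} with $\gamma=\pd M$ applies at a dense set of points $p$ of this region. At such a point it gives $\pd_uF_1(p,\lambda)=\pd_uF_2(p,\lambda)$ for all $\lambda$. We conclude by continuity and integration in $\lambda$. \qed

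\section{Nonuniqueness with partial data}\label{s7}
We prove Theorem \ref{t4}. A nonlinearity near $\gamma$ forces an integral bound on every solution that exists up to time $T$. Behind an obstacle, this bound becomes a pointwise one.

\textbf{Proof of Theorem \ref{t4}.}
Let $M=\{x\in\R^2:\ 1\leq|x|\leq20\}$, $T=12$ and $e_1=(1,0)$. Put
$$\gamma=\{x\in\pd M:\ |x-e_1|<1/10\},\qquad\Gamma=\{x\in M:\ |x-e_1|\leq1/2\}.$$
Since $d(-2e_1,\gamma)\leq1+\pi$, a small ball $\mathcal U$ centered at $(6,-2e_1)$ has its closure in $D_\gamma^{\max}\cap\{t<7\}$. By finite speed of propagation, all solutions considered below vanish near the outer circle.

\emph{Step 1: the shadow.} No ray from $-2e_1$, direct or reflected by the unit circle, meets $\Gamma$. Indeed, a segment from $-2e_1$ to $\Gamma$ crosses the open unit disc. A ray reflected at $y$ has $y\cdot e_1\leq-1/2$ and stays in $\{x\cdot y\geq1\}$, whereas $x\cdot y\leq0$ on $\Gamma$. The same conclusion holds for rays from points near $-2e_1$.

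For $p\in\overline{\mathcal U}$, let $G_p$ solve $\Box G_p=\delta_p$ with zero Dirichlet data and with $G_p=0$ for large $t$. Outside a strictly convex obstacle, singularities propagate along reflected straight rays, and tangent rays continue straight on (\cite{MS}, \cite[Chapter 24]{Ho}). So, for $\mathcal U$ small, $G_p$ is smooth up to the boundary on $[0,7]\times\Gamma$.

The same holds for any source in $H^{-2}(\R^3)$ supported in $\overline{\mathcal U}$. By the closed graph theorem, the $G_p$ are bounded in $\mathcal C^1([0,7]\times\Gamma)$. With $\Phi(x)=\log|x|$, it follows that
\begin{equation}\label{green}
|G_p|\leq C\Phi,\qquad|\nabla G_p|\leq C\qquad\text{on }[0,7]\times\Gamma,\quad p\in\overline{\mathcal U}.
\end{equation}

\emph{Step 2: a universal bound.} We use the test function method \cite{MP}. Let $Y=\{|x-e_1|\leq2/5\}\cup\{t\geq8\}\subset Q$. Choose $a\in\mathcal C^\infty(Q)$ nonnegative, with $a\geq1$ on $Y$ and $a=0$ on $\{t\leq7,\ x\notin\Gamma\}$. Let $\zeta=\zeta_0(x)\zeta_1(t)$, where $\zeta_0,\zeta_1$ are smooth with values in $[0,1]$ and
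\begin{itemize}
\item $\zeta_0=0$ for $|x-e_1|\leq1/5$, and $\zeta_0=1$ for $|x-e_1|\geq2/5$;
\item $\zeta_1=1$ for $t\leq8$, and $\zeta_1=0$ for $t\geq9$.
\end{itemize}

Let $u$ be a smooth solution of $\Box u=au^4+H$ with $H\geq0$, zero initial data, and Dirichlet data in $\mathcal H_\gamma$. We test the equation against $\zeta^3\Phi$. There are no boundary terms. Since $\Phi$ is harmonic, $\Box(\zeta^3\Phi)$ is supported in $Y$ and bounded by $C\zeta$. By H\"older's inequality,
$$\mathcal J:=\int_Qau^4\zeta^3\Phi\leq C\int_Y\zeta|u|\leq C\mathcal J^{1/4}\Big(\int_Q\Phi^{-1/3}\Big)^{3/4}.$$
The last integral is finite. So $\mathcal J$ and $\int_Y\zeta|u|$ are bounded independently of $u$ and $H$.

Suppose in addition that $H$ vanishes up to the time of a point $p\in\mathcal U$. The function $\zeta^3u$ has zero Dirichlet data, so $u(p)=\langle G_p,\Box(\zeta^3u)\rangle$. An integration by parts gives
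$$u(p)=\int_{[0,7]\times\Gamma}\Big(G_p\,\zeta^3au^4+u\,\big(2\nabla G_p\cdot\nabla(\zeta^3)+G_p\Delta(\zeta^3)\big)\Big).$$
By \eqref{green}, we have $|u(p)|\leq C(\mathcal J+\int_Y\zeta|u|)\leq K$, with $K$ independent of $u$, $H$ and $p$.

\emph{Step 3: the two terms.} Let $b\in\mathcal C_0^\infty(\mathcal U)$ be nonnegative and not identically zero. Let $\psi\in\mathcal C^\infty(\R)$ be nonnegative and vanish exactly on $[-K-1,K+1]$. Put
$$F_1(t,x,u)=-a(t,x)u^4,\qquad F_2(t,x,u)=F_1(t,x,u)-b(t,x)\psi(u).$$
Let $u$ solve \eqref{ibvp} with $f\in\mathcal H_\gamma$, for either of these terms. Suppose that $|u|\geq K+1$ somewhere on $\supp b$, and let $p$ be an earliest such point. Then $b\psi(u)$ vanishes up to the time of $p$, and Step 2 gives $|u(p)|\leq K$, a contradiction. Hence $b\psi(u)=0$ on $Q$, and $u$ solves both equations. On the other hand, $F_1-F_2=b\psi$ is not linear in $u$ where $b>0$. \qed

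\section{Appendix}
We collect the facts about the forward problem used above. For an integer $m\geq0$, let $H^m_+$ be the closure in $H^m(Q)$ of the smooth functions vanishing near $t=0$.

Let $V$ be smooth, $H\in H_+^m$ and $h\in\mathcal C_0^\infty((0,T]\times\pd M)$. By \cite{LLT} or \cite[Theorem 24.1.1]{Ho}, problem \eqref{lin} has a unique solution $v\in H^{m+1}_+$, and
\begin{equation}\label{energy}
\norm v_{H^{m+1}(Q)}\leq C\big(\norm H_{H^m(Q)}+\norm h_{H^{m+1}(\Sigma)}\big).
\end{equation}
Finite speed of propagation takes the following form. If $\psi$ is $1$-Lipschitz on $M$, and $H$ and $h$ vanish on $\{t\leq\psi(x)\}$, then so does $v$. Both statements also hold with time reversed.

We also use Moser's inequality \cite[Chapter 13, Section 3]{Tay}. For $F\in\mathcal A$ and $\norm u_{L^\infty}\leq K$,
\begin{equation}\label{moser}
\norm{F(\cdot,u)}_{H^m(Q)}\leq C(F,K,m)\norm u_{H^m(Q)}.
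\end{equation}

\begin{lem}\label{forward}
Let $F\in\mathcal A$. Problem \eqref{ibvp} has at most one smooth solution. Let $f\in\mathcal K_F$, $h_1,\dots,h_k\in\mathcal H_{\pd M}$ and $m>(n+1)/2$. Then $f_s=f+\sum_ls_lh_l$ belongs to $\mathcal K_F$ for $s$ near $0$, and $s\mapsto u_{F,f_s}$ is smooth with values in $H^m(Q)$.
\end{lem}

\begin{proof}
The difference of two smooth solutions solves a linear problem with a smooth potential and zero data, so it vanishes. The same argument shows that $u_{F,f}$ vanishes near $t=0$.

Let $v_s$ solve \eqref{lin} with $V=H=0$ and $h=f_s$. Let $\mathcal GH$ be the solution of \eqref{lin} with $V=0$ and $h=0$. Problem \eqref{ibvp} with input $f_s$ reads
$$u-v_s+\mathcal GF(\cdot,u)=0,\qquad u\in H^m_+.$$
Since $m>(n+1)/2$, the left side is a smooth function of $(s,u)$. Its derivative in $u$ at $(0,u_{F,f})$ is $\mathrm{Id}+\mathcal G\,\pd_uF(\cdot,u_{F,f})$. This is a compact perturbation of the identity by \eqref{energy}, and it is injective by uniqueness for \eqref{lin}. The implicit function theorem gives solutions in $H^m_+$ depending smoothly on $s$. Repeated use of \eqref{energy} and \eqref{moser} shows that they are smooth on $Q$.
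\end{proof}

\end{document}
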